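\documentclass[11pt,letterpaper]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage[nameinlink,capitalise,noabbrev]{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ce}{\coloneqq}
\newcommand{\sm}{\setminus}
\newcommand{\es}{\varnothing}
\newcommand{\tr}{\tilde r}
\newcommand{\F}{\mathcal{F}}
\newcommand{\mP}{\mathcal{P}}

\title{On the off-diagonal online Ramsey numbers \\ of cliques and cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The online Ramsey number $\tr(H,K_t)$ is the number of edges that Builder needs in order to force a red $H$ or a blue $K_t$, when Painter colors each edge as soon as it is drawn. Using a container lemma for nearly independent sequences, we prove that for every fixed $s \ge 3$,
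\[
\Omega\left(\frac{t^{s}}{(\log t)^{2s-2}}\right) = \tr(K_s,K_t) = O(t^s).
\]
The exponent was previously known only for $s=3$. The result extends to any number of colors. We also determine the exponent for every fixed cycle $C_\ell$: with $\kappa = \lceil \ell/2 \rceil - 1$, we have
\[
\Omega\left(\frac{t^{2+1/\kappa}}{(\log t)^{5+2/\kappa}}\right) = \tr(C_\ell,K_t) = O\left(t^{2+1/\kappa}\right).
\]
In particular, $\tr(C_4,K_t) = t^{3+o(1)}$.
\end{abstract}

\section{Introduction}

The \emph{online Ramsey game} is played by Builder and Painter on an infinite set of vertices. In each round, Builder draws a new edge and Painter colors it red or blue. For a graph $H$, the \emph{online Ramsey number} $\tr(H,K_t)$ is the least $M$ such that Builder can force a red copy of $H$ or a blue copy of $K_t$ within $M$ rounds. Throughout, $H$ is fixed and $t$ tends to infinity.

The game was introduced by Beck~\cite{beck} and independently by Kurek and Ruci\'nski~\cite{kurek}. Painter may copy a fixed Ramsey coloring, and Builder may draw a complete graph. Hence, the classical Ramsey number $r(H,K_t)$ gives
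\begin{equation} \label{equ::trivial}
\frac{1}{2}\, r(H,K_t) \le \tr(H,K_t) \le \binom{r(H,K_t)}{2}.
\end{equation}
For cliques, Conlon, Fox, Grinshpun, and He~\cite{cfgh} proved that
\[
t^{(2-\sqrt{2})s+O(1)} \le \tr(K_s,K_t) = O\left(\frac{t^s}{(\log t)^{\lfloor s/2 \rfloor -1}}\right).
\]
They also showed that $\tr(K_3,K_t) = \Omega(t^3/(\log t)^2)$, which settles the exponent for $s=3$. Guo and Warnke~\cite{guo} extended this last bound to
\begin{equation} \label{equ::guo}
\tr(H,K_t) = \Omega\left(t \cdot (t/\log t)^{m_2(H)}\right),
\end{equation}
where the $2$-density $m_2(H)$ equals $(s+1)/2$ for $K_s$ and $(\ell-1)/(\ell-2)$ for $C_\ell$.

The classical problem has since seen great progress. After Mattheus and Verstra\"ete~\cite{mattheus} treated the case $s=4$, Brada\v{c}~\cite{bradac} proved that $r(K_s,K_t) = \Omega(t^{s-1}/(\log t)^{2s-4})$ for all $s \ge 3$, and the sharp power of the logarithm for $s\ge 5$ is announced in~\cite{openai}. Together with~\eqref{equ::trivial} and~\eqref{equ::guo}, this gives what are, to our knowledge, the best lower bounds so far:
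\[
\tr(K_4,K_t) \ge t^{7/2-o(1)}
\qquad \text{and} \qquad
\tr(K_s,K_t) \ge t^{s-1-o(1)} \quad \text{for } s \ge 5.
\]
Since $r(K_s,K_t) = O(t^{s-1})$ by~\cite{erdosszekeres}, no estimate of the classical Ramsey number can raise the exponent any further through~\eqref{equ::trivial}.

Our first result closes the remaining polynomial gap.

\begin{theorem} \label{thm::clique}
For every integer $s \ge 3$, we have
\[
\Omega\left(\frac{t^{s}}{(\log t)^{2s-2}}\right) = \tr(K_s,K_t) = O(t^s).
\]
\end{theorem}

\noindent
The upper bound is known, as noted above. The theorem is the case $k=1$ of the following statement. Let $\tr(K_{s_1},\ldots,K_{s_k},K_t)$ be defined by the game in which Painter has the colors $1,\ldots,k$ and blue, and Builder wants a blue $K_t$ or, for some $h$, a copy of $K_{s_h}$ in color $h$.

\begin{theorem} \label{thm::multi}
For all integers $k \ge 1$ and $s_1,\ldots,s_k \ge 3$, letting $\sigma \ce \sum_{h=1}^k (s_h-2)$, we have
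\[
\Omega\left(\frac{t^{\sigma+2}}{(\log t)^{2\sigma+2}}\right) = \tr(K_{s_1},\ldots,K_{s_k},K_t) = O\left(t^{\sigma+2}\right).
\]
\end{theorem}

\noindent
We follow the approach that Balogh, Chen, and Luo~\cite{bcl} used for the generalized Erd\H{o}s--Rogers function, which builds on~\cite{kleitman,alonrodl,mubayi}. One starts from a locally dense clique-free graph, covers its \emph{nearly} independent sets by small containers, and samples the vertices at random. Their container algorithm copes with edges inside a set in two ways: it puts a few vertices aside, and it discards a candidate only after a counter has passed a threshold. Our Container Lemma (\cref{lem::container}) does both in the digraph of Brada\v{c}~\cite{bradac}, with the dimension of a subspace as the counter.

Nearly independent sets enter through an idea from~\cite{cfgh}. Painter uses blue on the first $D \approx t/(\log t)^2$ edges at each vertex, and only then assigns that vertex a random position in the digraph. Builder thus pays about $D$ rounds per vertex, but in return he may exempt $D$ pairs at each vertex from the rule of the digraph. The exempt pairs in a $t$-set can far outnumber the arcs that a typical $t$-set spans, so a container lemma based on the number of edges is of no use here. We use instead that the exemptions of a vertex are chosen before its position is known. The new step is to show that it is enough to put aside the exempt sets of $O(\log t)$ well-chosen vertices.

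We next turn to cycles. Here the classical problem is notoriously difficult. For example, $r(C_4,K_t)$ is only known to lie between $t^{3/2-o(1)}$ and $t^{2}$; see~\cite{campos} for the history. In the online game, \eqref{equ::guo} gives $\tr(C_\ell,K_t) \ge t^{2+1/(\ell-2)-o(1)}$. We improve this exponent for every $\ell \ge 4$ and obtain the correct one.

\begin{theorem} \label{thm::cycle}
For every integer $\ell \ge 3$, letting $\kappa \ce \lceil \ell/2 \rceil -1$, we have
\[
\Omega\left(\frac{t^{2+1/\kappa}}{(\log t)^{5+2/\kappa}}\right) = \tr(C_\ell,K_t) = O\left(t^{2+1/\kappa}\right).
\]
The lower bound holds even if Painter must avoid all red cycles of length at most $2\kappa+2$.
\end{theorem}

\noindent
In particular,
\[
\tr(C_4,K_t) = t^{3+o(1)}
\qquad \text{and} \qquad
\tr(C_5,K_t),\ \tr(C_6,K_t) = t^{5/2+o(1)}.
\]
This proof does not use containers. Painter colors at random and refuses to close short red cycles, in the spirit of~\cite{erdos1961,cfgh,guo}, and she also caps the red degrees. The main work is a bound on the number of short red walks between the vertices of a $t$-set. Builder's strategy is an online form of an argument of Erd\H{o}s, Faudree, Rousseau, and Schelp~\cite{efrs}.

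\begin{remark}
Our results determine the exponents of $t$, but not the powers of $\log t$. For the triangle, the power of $\log t$ in~\cite{cfgh} is better than ours.
\end{remark}

\cref{sec::container} contains the Container Lemma and the proof of \cref{thm::multi}. \cref{sec::cycle} contains the proof of \cref{thm::cycle} and can be read independently.

\textbf{Notation.} We write $[m] \ce \{1,\ldots,m\}$, with $[0]=\es$. For vertex sets $X,Y$ of a graph $G$, let $e_G(X,Y)$ be the number of ordered pairs $(x,y) \in X \times Y$ with $xy \in E(G)$. Logarithms are natural unless a base is shown, and $t$ is always sufficiently large. To prove a lower bound $M$, we fix an arbitrary deterministic strategy of Builder and find a way for Painter to survive $M$ rounds against it. We may assume that Builder draws exactly $M$ edges.

\section{The Container Method} \label{sec::container}

We first recall the digraph from~\cite{bradac}. Let $d \ge 2$ and let $q$ be a prime. Let $\mP$ be the set of \emph{points}, that is, one-dimensional subspaces, of $\mathbb{F}_q^{d+1}$, and write $\perp$ for orthogonality under the standard bilinear form. A subspace of dimension $\rho$ contains at most $2q^{\rho-1}$ points and is orthogonal to at most $2q^{d-\rho}$ points.

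Each point is orthogonal to $(q^d-1)/(q-1)$ points, which is a proportion $\eta \in [1/(2q),1/q]$ of $\mP$. Any two distinct points are both orthogonal to $(q^{d-1}-1)/(q-1)$ points. So all nontrivial eigenvalues of the orthogonality matrix have absolute value $q^{(d-1)/2}$. Let $I(X,Y)$ be the number of pairs $(x,y) \in X\times Y$ with $x \perp y$. The Expander Mixing Lemma (see~\cite[Corollary 9.2.5]{alonspencer}) gives
\begin{equation} \label{equ::mixing}
\bigl| I(X,Y) - \eta |X||Y| \bigr| \le \left(q^{d-1}|X||Y|\right)^{1/2}
\qquad \text{for all } X,Y \subseteq \mP.
\end{equation}

Let $\F_d \ce \{(x,y) \in \mP^2 : x \perp y\}$ be the set of \emph{flags}, so $|\F_d| \ge q^{2d-1}$. We write
\[
(x,y) \to (x',y') \qquad \text{if} \qquad x \perp y' \ \text{ and } \ x' \not\perp y.
\]

\begin{lemma}[Brada\v{c}~\cite{bradac}] \label{lem::free}
There are no flags $f_1,\ldots,f_{d+1} \in \F_d$ with $f_i \to f_j$ for all $i<j$.
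\end{lemma}

\begin{proof}
Suppose that $f_i=(x_i,y_i)$ are such flags. For $i \le d$, the point $x_{i+1}$ is orthogonal to $y_{i+1},\ldots,y_{d+1}$ but not to $y_i$. Hence, $y_1,\ldots,y_{d+1}$ span $\mathbb{F}_q^{d+1}$. But they are all orthogonal to $x_1$, a contradiction.
\end{proof}

In the next lemma, $E_j$ is the set of earlier indices from which $j$ is exempt. It will be important that the container for $f_j$ depends only on $E_j$, the index set $U$, and the flags before $f_j$.

\begin{lemma}[Container Lemma] \label{lem::container}
For every $d \ge 2$, there is $K \ge 1$ such that for every prime $q$, one can assign to each pair $S,T \subseteq \F_d$ a set $C(S,T) \subseteq \F_d$ of size at most $Kq^d$ with the following property. Let $f_1,\ldots,f_t \in \F_d$, and let $E_j \subseteq [j-1]$ have size at most $D$ for every $j \in [t]$. If $f_i \not\to f_j$ for all $j \in [t]$ and $i \in [j-1]\sm E_j$, then there exist $B,U \subseteq [t]$ such that
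\begin{enumerate}[(i)]
\item $|B| \le KD\log q$,
\item $|U| \le Kq\log q$,
\item $f_j \in C(S_j,T_j)$ for every $j \in [t] \sm (B \cup U)$, where
\[
S_j \ce \{f_i : i \in [j-1]\sm E_j\} \qquad \text{and} \qquad T_j \ce \{f_i : i \in [j-1] \cap U\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The subspaces $W_S(z)$ and the sets $X_\rho, Y_\rho$ below are modeled on the count of independent tuples in~\cite{bradac}, which is the case without exemptions. For $S \subseteq \F_d$, $z \in \mP$, and $0 \le \rho \le d$, let
\[
W_S(z) \ce \operatorname{span}\{y : (x,y) \in S \text{ for some } x \perp z\}
\quad \text{and} \quad
Z_\rho(S) \ce \{z \in \mP : \dim W_S(z) \le \rho\}.
\]
Note that $Z_\rho(S)$ can only shrink when $S$ grows. For $T \subseteq \F_d$, writing $Z = Z_\rho(T)$, let
\begin{align*}
X_\rho(T) &\ce \{x \in \mP : x \perp z \text{ for fewer than } |Z|/(4q) \text{ points } z \in Z\},\\
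Y_\rho(T) &\ce \{y \in \mP : y \subseteq W_T(z) \text{ for more than } |Z|/(8q) \text{ points } z \in Z\}.
\end{align*}
We define $C(S,T)$ to be the set of flags $(x,y)$ such that $x \perp W_S(y)$ and, for $\rho \ce \dim W_S(y)$,
\begin{equation} \label{equ::defC}
|Z_\rho(S)| \le 2|Z_\rho(T)|
\qquad \text{and} \qquad
\bigl( x \in X_\rho(T) \ \text{ or } \ y \in Y_\rho(T) \bigr).
\end{equation}
The condition $x \perp W_S(y)$ forces $\rho \le d$, so this is well defined.

\begin{claim}
$|C(S,T)| \le 70(d+1)q^d$.
\end{claim}

\begin{proof}
We count the flags $(x,y) \in C(S,T)$ with a given value of $\rho$. If there is any, then $1 \le |Z_\rho(S)| \le 2|Z|$, where $Z \ce Z_\rho(T)$. Let $X \ce X_\rho(T)$ and $Y \ce Y_\rho(T)$.

By definition, $I(X,Z) \le |X||Z|/(4q)$. Since $\eta \ge 1/(2q)$, inequality~\eqref{equ::mixing} gives $|X||Z| \le 16q^{d+1}$, and hence $|X||Z_\rho(S)| \le 32q^{d+1}$. Using~\eqref{equ::mixing} again, the number of flags with $x \in X$ is at most
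\[
I(X,Z_\rho(S)) \le 32q^d + \sqrt{32}\,q^d \le 38q^d.
\]
For $z \in Z$, the subspace $W_T(z)$ contains at most $2q^{\rho-1}$ points. By double counting, $|Y| \le 16q^\rho$. Given $y$, the condition $x \perp W_S(y)$ leaves at most $2q^{d-\rho}$ choices for $x$. So at most $32q^d$ flags have $y \in Y$. It remains to sum over $\rho$.
\end{proof}

Now let $f_j=(x_j,y_j)$ and $E_j$ be as in the statement. We first choose the indices to be put aside. For every $0\le \rho \le d$ and every integer $a \ge 0$, let $j(\rho,a)$ be the \emph{largest} $j \in [t]$ with $|Z_\rho(S_j)| \ge 2^a$, if such a $j$ exists. Let
\[
B \ce \bigcup_{\rho,a} E_{j(\rho,a)}.
\]
As $|\mP| \le 2q^d$, the union has at most $(d+1)(2+d\log_2 q)$ terms. This gives (i).

We build $U$ by going through the indices $j \in [t] \sm B$ in increasing order, so that $T_j$ is known when we reach $j$. We add $j$ to $U$ if there is some $0 \le \rho \le d$ with
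\begin{equation} \label{equ::add}
Z_\rho(T_j) \ne \es, \qquad x_j \notin X_\rho(T_j), \qquad \text{and} \qquad y_j \notin Y_\rho(T_j).
\end{equation}

\begin{claim}
$|U| = O_d(q\log q)$.
\end{claim}

\begin{proof}
Fix $\rho$, and consider the potential
\[
\Phi(T) \ce \sum_{z \in Z_\rho(T)} \bigl(\rho+1-\dim W_T(z)\bigr).
\]
It does not increase when $T$ grows, and $|Z_\rho(T)| \le \Phi(T) \le (d+1)|Z_\rho(T)|$. Suppose that $j \in U$ satisfies~\eqref{equ::add} for this $\rho$, and let $Z \ce Z_\rho(T_j)$. At least $|Z|/(4q)-|Z|/(8q) = |Z|/(8q)$ points $z \in Z$ satisfy both $x_j \perp z$ and $y_j \not\subseteq W_{T_j}(z)$. For each of them, adding $f_j$ to $T_j$ increases $\dim W_{T_j}(z)$ by one. Hence,
\[
\Phi(T_j \cup \{f_j\}) \le \left(1-\frac{1}{8(d+1)q}\right)\Phi(T_j).
\]
The potential starts at a value of at most $2(d+1)q^d$, and it is at least $1$ before each such step. So there are at most $1+8(d+1)q\log(2(d+1)q^d)$ such steps for each $\rho$.
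\end{proof}

\begin{claim}
$f_j \in C(S_j,T_j)$ for every $j \in [t]\sm(B\cup U)$.
\end{claim}

\begin{proof}
If $(x,y) \in S_j$ and $x \perp y_j$, then $x_j \perp y$, because $(x,y) \not\to f_j$. Thus, $x_j \perp W_{S_j}(y_j)$, and $\rho \ce \dim W_{S_j}(y_j) \le d$. Since $y_j \in Z_\rho(S_j)$, there is an integer $a \ge 0$ with $2^a \le |Z_\rho(S_j)| < 2^{a+1}$. Then $j^* \ce j(\rho,a)$ exists and $j^* \ge j$.

The set $U$ is disjoint from $B$, which contains $E_{j^*}$. Therefore, $T_j \subseteq S_{j^*}$, and
\[
|Z_\rho(T_j)| \ge |Z_\rho(S_{j^*})| \ge 2^a > |Z_\rho(S_j)|/2.
\]
This is the first condition in~\eqref{equ::defC}, and it shows that $Z_\rho(T_j) \neq \es$. As $j \notin B$ was not added to $U$, condition~\eqref{equ::add} fails. So $x_j \in X_\rho(T_j)$ or $y_j \in Y_\rho(T_j)$, which is the second condition in~\eqref{equ::defC}.
\end{proof}

The lemma follows by taking $K$ large in terms of $d$.
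\end{proof}

We now sample at random. As in~\cite{alonrodl}, different colors use independent samples. Fix $s_1,\ldots,s_k \ge 3$, and let $d_h \ce s_h-1$, so that $\sigma = \sum_h (d_h-1)$. Let
\[
D \ce \left\lfloor \frac{t}{(\log t)^2} \right\rfloor,
\]
and use Bertrand's postulate to choose a prime $q$ with $D/3 \le q \le D$. A \emph{label} is a tuple $F=(f^1,\ldots,f^k)$ with $f^h \in \F_{d_h}$ for every $h \in [k]$.

\begin{proposition} \label{pro::labels}
There is $c = c(s_1,\ldots,s_k)>0$ such that the following holds for $N \ce \lfloor c\,t q^\sigma \rfloor$. For each $j \in [N]$, let $E_j$ be a function that maps sequences of $j-1$ labels to subsets of $[j-1]$ of size at most $D$. Then there are labels $F_1,\ldots,F_N$ such that every $t$-set $I \subseteq [N]$ contains indices $i<j$ with
\[
i \notin E_j(F_1,\ldots,F_{j-1}) \qquad \text{and} \qquad f_i^h \to f_j^h \ \text{ for some } h \in [k].
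\]
\end{proposition}

\begin{proof}
Choose $F_1,\ldots,F_N$ independently and uniformly at random, and abbreviate $E_j(F_1,\ldots,F_{j-1})$ to $E_j$. Call a $t$-set $I$ \emph{bad} if it has no such pair $i<j$. Let $K$ be the largest of the constants given by \cref{lem::container} for $d_1,\ldots,d_k$, and let $C_h(\cdot,\cdot)$ denote the containers in $\F_{d_h}$.

Fix $I$. If $I$ is bad, then for each $h$ we apply \cref{lem::container} to the sequence $(f_j^h)_{j \in I}$ with the exempt sets $E_j \cap I$. This gives sets $B^h,U^h \subseteq I$. Let $J \ce I \sm \bigcup_h (B^h \cup U^h)$. Then
\begin{equation} \label{equ::sizeJ}
|I \sm J| \le kK(D+q)\log q \le \frac{2kKt}{\log q},
\end{equation}
and for all $j \in J$ and $h \in [k]$, we have
\begin{equation} \label{equ::inC}
f_j^h \in C_h\Bigl(\{f_i^h : i \in (I \cap [j-1]) \sm E_j\},\ \{f_i^h : i \in U^h \cap [j-1]\}\Bigr).
\end{equation}

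There are at most $2^{(k+1)t}$ ways to choose subsets $J,U^1,\ldots,U^k$ of $I$. Fix one that satisfies~\eqref{equ::sizeJ}. The containers in~\eqref{equ::inC} are then determined by $F_1,\ldots,F_{j-1}$. So, conditionally on these labels, the probability that~\eqref{equ::inC} holds for all $h$ is at most
\[
\prod_{h=1}^k \frac{Kq^{d_h}}{q^{2d_h-1}} = K^kq^{-\sigma}.
\]
Exposing the labels in order and using~\eqref{equ::sizeJ}, we get
\[
\mathbb{P}(I \text{ is bad}) \le 2^{(k+1)t} K^{kt} q^{-\sigma(t-2kKt/\log q)} = \left(K_1q^{-\sigma}\right)^t,
\]
where $K_1 \ce 2^{k+1}K^ke^{2kK\sigma}$. With $c \ce 1/(2eK_1)$, the expected number of bad sets is at most $(eN/t)^t(K_1q^{-\sigma})^t \le 2^{-t} < 1$.
\end{proof}

\begin{proof}[Proof of \cref{thm::multi}]
We start with the lower bound. Let $N$ be as in \cref{pro::labels}, and let $M \ce \lfloor ND/2 \rfloor$. Given labels $F_1,\ldots,F_N$, Painter plays as follows.

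At the end of the round in which the degree of a vertex in Builder's graph reaches $D$, she gives that vertex the smallest unused positive integer as its \emph{number}. If both endpoints of an edge reach degree $D$ together, she numbers them in some fixed order. In $M$ rounds, at most $2M/D \le N$ vertices are numbered. An edge drawn at a vertex that has no number yet is colored blue. An edge drawn between the vertices numbered $i<j$ receives the least color $h$ with $f_i^h \to f_j^h$, and it is colored blue if there is no such $h$. By \cref{lem::free}, there is never a copy of $K_{s_h}$ in color $h$.

Fix a strategy of Builder. Let $E_j$ be the set of all $i<j$ such that the edge between the vertices $i$ and $j$ has already been drawn when the number $j$ is given out. If this number is never given out, let $E_j \ce \es$. Then $|E_j| \le D$. Until she gives out the number $j$, Painter consults only $F_1,\ldots,F_{j-1}$, so $E_j$ is a function of these labels. Let Painter use the labels that \cref{pro::labels} provides for these functions.

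Suppose that there is a blue $K_t$ after $M$ rounds. Its vertices have degree at least $t-1 \ge D$, so they are all numbered. Among their numbers, there are $i<j$ with $i \notin E_j$ and $f_i^h \to f_j^h$ for some $h$. The edge between these two vertices was drawn after both were numbered, so it is not blue, a contradiction. Therefore,
\[
\tr(K_{s_1},\ldots,K_{s_k},K_t) > M = \Omega(tq^\sigma D) = \Omega\left(\frac{t^{\sigma+2}}{(\log t)^{2\sigma+2}}\right).
\]

For the upper bound, Builder runs the Erd\H{o}s--Szekeres argument~\cite{erdosszekeres}. He starts with a set $A$ of $N_0 \ce 8(kt)^\sigma(t+\sigma)$ vertices. In each step, he picks a vertex $v \in A$ and joins it to the rest of $A$. If some color $h \in [k]$ appears on at least a $1/(kt)$ proportion of these edges, he replaces $A$ by the neighborhood of $v$ in that color. Otherwise, he replaces $A$ by the blue neighborhood of $v$, which contains at least a $1-1/t$ proportion of $A \sm \{v\}$.

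If $|A| \ge 2$ before a step, then $A \neq \es$ after it. So Builder wins once he has chosen some color $h$ in $s_h-1$ steps, or blue in $t-1$ steps. Until then, he has made at most $\sigma+t-2$ steps, at most $\sigma$ of them not blue, and so
\[
|A| \ge N_0(kt)^{-\sigma}(1-1/t)^t-(\sigma+t-2) \ge 2.
\]
Hence, he wins within $(\sigma+t)N_0 = O(t^{\sigma+2})$ rounds.
\end{proof}

\section{\texorpdfstring{Proof of \cref{thm::cycle}}{Proof of Theorem 3}} \label{sec::cycle}

Painter will refuse to color an edge red if its endpoints are close in the red graph. We need to show that this affects few pairs in any $t$-set. The following lemma does this. Its main point is the rounding in $\lfloor j/2 \rfloor$: an eigenvalue bound would lose a factor of $\Delta^{1/2}$ for odd $j$, which is the case needed for even cycles.

\begin{lemma} \label{lem::walks}
Let $\Delta \ge 2$ and $L \ge 1$. Let $R$ be a graph with maximum degree at most $\Delta$ and at most $t\Delta$ edges, such that
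\begin{equation} \label{equ::sparse}
e_R(X,Y) \le L\left(\frac{|X||Y|}{t}+|X|+|Y|\right) \qquad \text{for all } X,Y \subseteq V(R).
\end{equation}
Then for every $t$-set $S \subseteq V(R)$ and every $j \ge 1$, the number of walks of length $j$ with both ends in $S$ is at most $t\Delta^{\lfloor j/2 \rfloor}\Lambda^j$, where $\Lambda \ce 6L(1+j\log_2\Delta)$.
\end{lemma}

\begin{proof}
For real $x>0$, let $\tau(x) \in [0,1]$ be the distance from $\log_\Delta(x/t)$ to the nearest even integer, and let
\[
a(x) \ce \left(x\Delta^{\tau(x)}\right)^{1/2}
\qquad \text{and} \qquad
b(x) \ce \left(x\Delta^{-\tau(x)}\right)^{1/2}.
\]
As a function of $\log_\Delta x$, the distance $\tau$ is $1$-Lipschitz, so $a$ and $b$ are nondecreasing. We also have $\tau(x)+\tau(\Delta x)=1$. Hence,
\begin{equation} \label{equ::ab}
a(x)b(x)=x, \qquad a(x)a(\Delta x)=\Delta x, \qquad b(x)b(\Delta x)=x, \qquad a(t)=b(t)=t^{1/2}.
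\end{equation}

\begin{claim} \label{cla::two}
For nonempty $X,Y \subseteq V(R)$, with $x \ce |X|$ and $y \ce |Y|$, we have
\[
e_R(X,Y) \le 3L\,a(x)a(y) \qquad \text{and} \qquad e_R(X,Y) \le 3L\Delta\,b(x)b(y).
\]
\end{claim}

\begin{proof}
We may assume that $x \le y$. Suppose first that $x \le t$. By~\eqref{equ::sparse} and the degree bound, $e_R(X,Y) \le 3Lz$, where $z \ce \min\{\Delta x,y\}$. Since $x \ge z/\Delta$ and $y \ge z$, monotonicity and~\eqref{equ::ab} give $a(x)a(y) \ge z$ and $\Delta b(x)b(y) \ge z$, as required.

Suppose now that $x>t$. Then $e_R(X,Y) \le 2t\Delta \le 2\Delta b(x)b(y)$, which gives the second bound. If $y \le t\Delta$, then $a(x)a(y)=xy/t$, and~\eqref{equ::sparse} gives $e_R(X,Y) \le 3Lxy/t$. If $y>t\Delta$, then $a(x)a(y) \ge a(t)a(t\Delta)=t\Delta \ge e_R(X,Y)/2$.
\end{proof}

Let $w_i(v)$ be the number of walks of length $i$ from $v$ to $S$. Let $c_i \ce b$ for even $i$ and $c_i \ce a$ for odd $i$, and put $K_i \ce t^{1/2}\Delta^{\lfloor i/2\rfloor}\Lambda^i$.

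\begin{claim} \label{cla::induct}
For every $0 \le i \le j$ and every nonempty $X \subseteq V(R)$, we have $\sum_{v \in X}w_i(v) \le K_i\,c_i(|X|)$.
\end{claim}

\begin{proof}
We use induction on $i$. For $i=0$, the sum is at most $z \ce \min\{|X|,t\}$, and $z=a(z)b(z) \le t^{1/2}b(|X|)$.

Assume that the claim holds for some $i<j$. The values of $w_i$ are integers between $0$ and $\Delta^j$, so at most $1+j\log_2\Delta$ of the sets
\[
Y_h \ce \{v : 2^h \le w_i(v)<2^{h+1}\}, \qquad h = 0,1,2,\ldots,
\]
are nonempty. For each of these, the induction hypothesis gives $2^h|Y_h| \le K_i\,c_i(|Y_h|)$. By~\eqref{equ::ab}, this says that $2^h \le K_i/c_{i+1}(|Y_h|)$. By \cref{cla::two},
\[
e_R(X,Y_h) \le 3L\,\theta\, c_{i+1}(|X|)\,c_{i+1}(|Y_h|),
\]
where $\theta=1$ for even $i$ and $\theta=\Delta$ for odd $i$. Therefore,
\[
\sum_{v \in X}w_{i+1}(v) \le \sum_h 2^{h+1}e_R(X,Y_h) \le \Lambda\,\theta K_i\,c_{i+1}(|X|) = K_{i+1}\,c_{i+1}(|X|). \qedhere
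\]
\end{proof}

The lemma is the case $i=j$ and $X=S$ of \cref{cla::induct}.
\end{proof}

For Builder's strategy, we use the following lemma from~\cite{efrs}, whose short proof we include.

\begin{lemma}[\cite{efrs}] \label{lem::layer}
Let $G$ be a $C_\ell$-free graph, and let $Q$ be a set of vertices that all have the same depth $i \le (\ell-1)/2$ in some rooted tree contained in $G$. Then $Q$ contains an independent set of size at least $|Q|/(\ell-2)$.
\end{lemma}

\begin{proof}
Order $Q$ by a depth-first search of the tree. For $u<v<w$ in $Q$, the tree distance between $u$ and $w$ is the larger of the tree distances from $v$ to $u$ and from $v$ to $w$. Suppose that $G[Q]$ has an increasing path with $\ell-2$ edges. Choose an edge of this path whose ends are at the largest tree distance, say $2h$. Then $2 \le 2h \le \ell-1$, so some subpath with $\ell-2h$ edges contains this edge. The ends of the subpath are at tree distance $2h$, and the tree path between them completes a copy of $C_\ell$, a contradiction. Hence, coloring each vertex by the length of the longest increasing path ending there gives a proper coloring of $G[Q]$ with at most $\ell-2$ colors.
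\end{proof}

\begin{proof}[Proof of \cref{thm::cycle}]
Note that $\ell \in \{2\kappa+1,2\kappa+2\}$. We start with the lower bound. Let $c>0$ be sufficiently small in terms of $\kappa$, and let
\[
p \ce \frac{16\log t}{t}, \qquad
\Delta \ce \left\lfloor \frac{c\,t^{1/\kappa}}{(\log t)^{4+2/\kappa}} \right\rfloor, \qquad
M \ce \left\lfloor \frac{t\Delta}{80p} \right\rfloor = \Theta\left(\frac{t^{2+1/\kappa}}{(\log t)^{5+2/\kappa}}\right).
\]
Painter identifies the vertices that Builder uses with elements of $[2M]$, in order of first appearance. Note that $2M \le t^3$. Before the game, she samples a binomial random graph $\Gamma \sim G(2M,p)$.

Call an edge \emph{open} if, at the time it is drawn, both of its endpoints have red degree less than $\Delta$ and their distance in the red graph is greater than $2\kappa+1$. Painter colors an edge red if it is open and belongs to $\Gamma$, and blue otherwise. Let $R \subseteq \Gamma$ be the red graph on $[2M]$ after $M$ rounds. Then $R$ has maximum degree at most $\Delta$ and no cycle of length at most $2\kappa+2$.

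\begin{claim} \label{cla::random}
For every fixed strategy of Builder, the following hold with high probability.
\begin{enumerate}[(a)]
\item $R$ has at most $t\Delta/40$ edges.
\item $R$ satisfies~\eqref{equ::sparse} with $L \ce 192\log t$.
\item Every $t$-set $S \subseteq [2M]$ in which at least $t^2/4$ open edges were drawn contains a red edge.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\xi_m$ be the indicator of the event that the $m$th edge drawn belongs to $\Gamma$. This edge has not been drawn before, and both the edge and whether it is open are determined by $\xi_1,\ldots,\xi_{m-1}$. Hence, conditionally on these variables, $\xi_m=1$ with probability $p$.

By Chernoff's bound, $\sum_m \xi_m \le 2pM \le t\Delta/40$ with high probability, which gives (a). For a fixed $S$, the probability that at least $t^2/4$ open edges are drawn in $S$ and none of them is red is at most $(1-p)^{t^2/4} \le t^{-4t}$. There are at most $t^{3t}$ choices for $S$, so (c) follows.

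For (b), fix sets $X,Y$ of sizes $x,y \ge 1$. The number of edges of $\Gamma$ with one end in $X$ and the other in $Y$ is binomial with mean at most $pxy$. By Chernoff's bound, it exceeds $u \ce 6pxy+6(x+y)\log t$ with probability at most $2^{-u} \le t^{-4(x+y)}$. There are at most $t^{3(x+y)}$ pairs of sets of these sizes, and $\sum_{x,y\ge1}t^{-(x+y)}=o(1)$. So, with high probability, $e_R(X,Y) \le e_\Gamma(X,Y) \le 2u \le L(xy/t+x+y)$ for all $X$ and $Y$.
\end{proof}

Fix a graph $\Gamma$ for which (a)--(c) hold, and suppose that $S$ spans a blue $K_t$. If an edge in $S$ was not open, then it has an endpoint of degree $\Delta$ in $R$, or its endpoints are at distance at most $2\kappa+1$ in $R$. By (a), at most $t/20$ vertices have degree $\Delta$, so there are at most $t^2/20$ edges of the first kind. By (a), (b), and \cref{lem::walks}, the number of edges of the second kind is at most
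\[
O_\kappa\left(t\Delta^\kappa(\log t)^{4\kappa+2}\right) = O_\kappa\left(c^\kappa t^2\right) \le t^2/20.
\]
Thus, at least $\binom{t}{2}-t^2/10 \ge t^2/4$ edges in $S$ were open, which contradicts (c). So Painter survives $M$ rounds.

For the upper bound, let $g \ce (\ell t)^{1/\kappa}$ and $N \ce \lceil (g+\kappa)\ell t \rceil$. We may assume that Painter never creates a red $C_\ell$. Builder maintains a blue clique $Q$ and a set $A$, disjoint from $Q$, such that all edges between $Q$ and $A$ are blue and no edge has been drawn inside $A$. Initially, $Q=\es$ and $|A|=N$.

The strategy proceeds in phases. To start a phase, Builder picks $v \in A$ and sets $L_0 \ce \{v\}$. Suppose that he has found layers $L_0,\ldots,L_i$, each more than $g$ times as large as the one before it.
\begin{itemize}
\item If $|L_i| \ge \ell t$, he draws all edges among $\ell t$ vertices of $L_i$. As $g^\kappa=\ell t$, this case occurs at the latest when $i=\kappa$. So \cref{lem::layer}, applied to the red graph, gives a blue $K_t$.
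\item Otherwise, $i<\kappa$. He draws all missing edges from $L_i$ to $A$, including those inside $L_i$. Let $L_{i+1}$ be the set of red neighbors of $L_i$ in $A \sm (L_0 \cup \cdots \cup L_i)$. If $|L_{i+1}|>g|L_i|$, he continues with $L_{i+1}$. If not, he ends the phase: by \cref{lem::layer}, the set $L_i$ contains a blue clique of size at least $|L_i|/\ell$, which he adds to $Q$, and he deletes $L_0 \cup \cdots \cup L_{i+1}$ from $A$.
\end{itemize}
The properties of $Q$ and $A$ are preserved. Call $w \ce |L_i| < \ell t$ the \emph{weight} of a phase that ends in the second way. Such a phase takes at most $\kappa wN$ rounds, deletes at most $(g+\kappa)w$ vertices from $A$, and adds at least $w/\ell$ vertices to $Q$. While $|Q|<t$, the total weight is less than $\ell t$, so $A \neq \es$ and Builder can start another phase. The total weight of all these phases is thus less than $2\ell t$. A phase that ends in the first way wins the game and takes at most $\kappa\ell tN+(\ell t)^2$ rounds. Altogether,
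\[
\tr(C_\ell,K_t) \le 3\kappa\ell tN+(\ell t)^2 = O\left(t^{2+1/\kappa}\right). \qedhere
\]
\end{proof}

\end{document}
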